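\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Four dimensional Hilbert spaces are complete for traces of words,
  but not for dagger compact closed categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  \noindent We give an equation that holds in all Hilbert spaces of
  dimension at most~4 but does not follow from the axioms of dagger
  compact closed categories. This answers a question of Selinger. We
  also prove completeness in dimension~4 for diagrams of unary boxes,
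  in dimension~5 for circuits, and in dimension $O(d\log k)$ for
  diagrams with $k$ boxes and diameter $d$.
\end{abstract}

\section{Introduction}

Selinger \cite{Sel12}, building on work of Hasegawa, Hofmann, and
Plotkin \cite{HHP08}, proved that every equation valid in finite
dimensional Hilbert spaces is valid in all dagger compact closed
categories. Kissinger \cite{Kis14} obtained the analogous theorem for
hypergraph categories. Selinger's proof spends one basis vector on each
wire of a diagram, and he asked whether a fixed dimension would do. He
recorded Par\'e's identity $\tr(AABBAB)=\tr(AABABB)$, which rules out
dimension~2, and left dimension~3 open.

The special case of traces of words has its own literature. Lawton,
Louder, and McReynolds \cite{LLM17} conjectured, in effect, that for
every $n$ a free group contains non-conjugate elements with the same
trace in all representations into $\mathrm{SL}_n(\C)$; see also
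\cite{Kap26}. Linear relations with many terms exist in every dimension
\cite{DK26}. The difficulty, for words as for diagrams, is that an
equation has only two terms.

This paper makes two contributions. (1) We answer Selinger's question
negatively, for dimension~3 and also for dimension~4. (2) We strengthen
his theorem by bounding the dimension that it needs. The bound is a
constant for two large classes of diagrams. In particular, no identity
of Par\'e's kind holds for $4\times4$-matrices, and it follows that the
conjecture of \cite{LLM17} is false. We do not settle whether some
dimension $n\geq5$ is complete for all diagrams.

Section~\ref{sec-statement} states the results, and
Section~\ref{sec-reductions} makes some routine reductions. The ideas
are outlined in Section~\ref{sec-informal}, and full proofs are in
Section~\ref{sec-technical}. Section~\ref{sec-general} treats other
rings and free groups, and lists what remains open.

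\section{Statement of the main results}\label{sec-statement}

We use the terminology of \cite{Sel12}. A well-typed equation follows
from the axioms of dagger compact closed categories if and only if its
two sides have isomorphic diagrams \cite{Sel07}, and we identify terms
with their diagrams. An isomorphism preserves the boundary, the labels,
and the numbering of the inputs and outputs ({\em ports}) of each
box. By bending wires as in \cite{Sel12}, we may assume that no duals
occur in the types of morphism variables or of the terms being
compared. This changes no dimensions.

Write $M\equiv_nN$ if $\sem M=\sem N$ for every interpretation that
sends each object variable to a non-zero Hilbert space of dimension at
most $n$.

\begin{thm}\label{thm-negative}
  There are closed diagrams $M,N$, with $24$ boxes each, such that
  $M\equiv_4N$, although $M=N$ does not follow from the axioms of
  dagger compact closed categories.
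\end{thm}

Call a diagram {\em unary} if each of its boxes has exactly one input
and one output. Call it {\em grounded} if every box has an input, and
walking backwards from any box, always through first inputs, leads to
an input of the diagram. For example, every circuit is grounded, where
by a circuit we mean a symmetric monoidal term all of whose boxes have
at least one input. The {\em diameter} of a diagram is the largest
distance between two boxes of the same connected component, with wires
regarded as undirected edges.

\begin{thm}\label{thm-positive}
  Let $M,N$ be terms of the same type. The equation $M=N$ follows from
  the axioms of dagger compact closed categories in each of these
  cases.
  \begin{enumerate}
  \item[(a)] $M$ is unary and $M\equiv_4N$.
  \item[(b)] $M$ is grounded and $M\equiv_5N$.
  \item[(c)] $M$ and $N$ are closed, each has at most $k$ boxes and
    diameter at most $d$, where $k,d\geq1$, and $M\equiv_nN$ for
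    $n=1+(2d+1)\lfloor\log_22k\rfloor$.
  \end{enumerate}
\end{thm}

Every equation reduces to a closed one, so (c) contains Selinger's
theorem. For diagrams of logarithmic diameter, it lowers the dimension
from the number of wires to $O(\log^2k)$.

\section{Reductions}\label{sec-reductions}

Suppose that $M\equiv_nN$ with $n\geq2$. Two reductions from
\cite{Sel12} respect the bound on the dimension.

\begin{itemize}
\item We may assume that $M$ and $N$ are {\em simple}, i.e., have no
  loops without boxes. Interpret one object variable $A$ as $\C^2$,
  the others as $\C$, and each box as the matrix whose only non-zero
  entry is a $1$ in the top left corner. The top left entry of a
  diagram with $m$ such loops of type $A$ is then $2^m$. So $M$ and $N$
  have the same loops, and these non-zero factors can be cancelled.
\item We may assume that $M$ and $N$ are {\em closed}, i.e., of type
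  $I\to I$. For fresh variables $s,t$ we have $t\circ M\circ s\equiv_n
  t\circ N\circ s$, and an isomorphism between these diagrams restricts
  to one between $M$ and $N$. If $M$ is unary, it has as many inputs as
  outputs, and we instead join the $i$th output to the $i$th input
  through a fresh unary box, for each $i$. This keeps $M$ unary.
\end{itemize}

An {\em $n$-coloring} of a diagram is a function from its wires to a
fixed set of $n$ colors. Its {\em profile} is the multiset that records,
for each box, its label and the color at each of its ports.

\begin{lem}\label{lem-profile}
  Let $M\equiv_nN$ be simple closed diagrams. Then each profile is
  realized by equally many $n$-colorings of $M$ and of $N$. In
  particular, $M$ and $N$ have the same multiset of box labels.
  Moreover, $\sem M=\sem N$ in dimension $n$ even if $f$ and
  $f^\dagger$ are interpreted independently.
\end{lem}

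\begin{proof}
  Interpret every object variable as $\C^n$. The denotation is a sum
  over $n$-colorings of products of matrix entries, and the resulting
  monomials correspond bijectively to profiles. The entries of
  $\sem{f^\dagger}$ are the conjugates of those of $\sem f$. A
  polynomial in complex variables and their conjugates that vanishes
  everywhere is zero, so the two denotations have the same
  coefficients.
\end{proof}

\section{Informal outline of the results}\label{sec-informal}

Antisymmetrizing four wires gives zero in dimension~3. This is a
relation between 24 diagrams. Now the alternating group $A_4$ is the
product of the Klein four-group and a group of order~3, and each of
these two factors is the symmetry group of a small diagram. If we put
one such diagram on each side of the wires, the twelve even terms become
isomorphic, and so do the twelve odd terms. What remains is an equation
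$v_+=v_-$. In dimension~4 this equation fails, but $v_+-v_-$ lies in the
kernel of a 3-form that we can draw. A ring of four boxes turns this
fact into an equation again.

For Theorem~\ref{thm-positive}(a), we must recover a periodic sequence
up to a shift. The classical tool is the triple correlation, which can
fail when Fourier coefficients vanish. Correlations of order six always
suffice for rational sequences \cite{GM95,Peb04}, and this would give
the result in dimension~6. To reach dimension~4, we correlate the word
with two auxiliary sequences of eigenvectors, none of whose Fourier
coefficients vanish.

For parts (b) and (c), we use colorings whose profiles reveal a piece
of the structure of the diagram.

\section{Technical development}\label{sec-technical}

\subsection{A counterexample in dimension 3}

Take the signature with object variables $A,B$ and morphism variables
\[ f:B\otimes B\to B\otimes B\otimes A,\qquad
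   g:B\otimes A\to B,\qquad h:B\to B\otimes A,
\]
together with their adjoints, which we do not use. We form three
diagrams in which all the $A$-wires are left open.
\begin{itemize}
\item $F$ has four $f$-boxes $f_0,\ldots,f_3$. For $j=1,2$, output $j$
  of $f_i$ is joined to input $j$ of $f_{i\oplus j}$, where $\oplus$ is
  bitwise addition modulo~2.
\item $G$ is a ring $g_1\to g_2\to g_3\to g_1$ of three $g$-boxes,
  joined by their $B$-wires.
\item $H$ is a ring $h_1\to h_2\to h_3\to h_4\to h_1$ of four
  $h$-boxes, joined likewise.
\end{itemize}
Fix an interpretation and let $V=\sem A$. The three diagrams denote
tensors $F^{abcd}$, $G_{abc}$, and $H^{abcd}$ on $V$, with indices
listed in the order of the boxes. Repeated indices are summed. The
tensors $G$ and $H$ are invariant under cyclic permutations of their
indices. The tensor $F$ is invariant under the Klein four-group $K$ of
the permutations $i\mapsto i\oplus j$ of $\{0,1,2,3\}$, because these
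preserve its wiring. Define two diagrams $I\to A$, of seven boxes each,
by
\[ v_+^x=F^{xabc}G_{abc},\qquad v_-^x=F^{xabc}G_{acb}. \]

\begin{lem}\label{lem-three}
  The diagrams $v_+$ and $v_-$ are not isomorphic. In every
  interpretation, there is an alternating tensor $\Lambda$ such that
  \begin{equation}\label{eqn-diff}
    v_+^x-v_-^x=\Lambda^{xabc}G_{abc}.
  \end{equation}
  In particular, $v_+\equiv_3v_-$.
\end{lem}

\begin{proof}
  An isomorphism fixes the output wire, hence $f_0$, hence every
  $f_i$. But the $g$-box attached to $f_1$ feeds the $g$-box attached
  to $f_2$ in $v_+$, and the one attached to $f_3$ in $v_-$.

  For a permutation $\pi$ of $\{0,1,2,3\}$, let
  \[ v_\pi^{x_0}=F^{x_{\pi0}x_{\pi1}x_{\pi2}x_{\pi3}}G_{x_1x_2x_3}. \]
  The symmetry of $F$ gives $v_{\pi\kappa}=v_\pi$ for $\kappa\in
  K$. Renaming the summed indices and using the symmetry of $G$ gives
  $v_{\gamma\pi}=v_\pi$ for $\gamma\in C=\langle(1\,2\,3)\rangle$. As
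  $K$ is normal in $S_4$ and $CK=A_4$, we have $C\pi K=A_4\pi$. So
  $v_\pi=v_+$ for even $\pi$, and $v_\pi=v_{(2\,3)}=v_-$ for odd
  $\pi$. This proves (\ref{eqn-diff}) with
  \[ \Lambda^{x_0x_1x_2x_3}=\frac1{12}\sum_{\pi\in S_4}
     \sgn(\pi)\,F^{x_{\pi0}x_{\pi1}x_{\pi2}x_{\pi3}}.
  \]
  An alternating tensor with four indices is zero if $\dim V\leq3$.
\end{proof}

\subsection{A counterexample in dimension 4}

Plug $v_\pm$ into a second copy of $G$ to get diagrams
$\Omega^\pm_{yz}=v_\pm^xG_{xyz}$ of ten boxes each. The diagrams of
Theorem~\ref{thm-negative} are
\[ M=H^{abcd}\,\Omega^+_{ac}\,\Omega^-_{bd},\qquad
   N=H^{abcd}\,\Omega^+_{ac}\,\Omega^-_{db}.
\]

\begin{lem}\label{lem-omega}
  Let $\omega^\pm_{yz}=\Omega^\pm_{yz}-\Omega^\pm_{zy}$. If $\dim
  V\leq4$, then $\omega^+=\omega^-$.
\end{lem}

\begin{proof}
  By Lemma~\ref{lem-three} we may assume that $\dim V=4$. Since $G$ is
  cyclically invariant, $\rho_{abc}=G_{abc}-G_{acb}$ is alternating. We
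  have $\omega^\pm_{yz}=v_\pm^x\rho_{xyz}$, so (\ref{eqn-diff}) gives
  \[ \omega^+_{yz}-\omega^-_{yz}
     =\tfrac12\,\Lambda^{xabc}\rho_{abc}\,\rho_{xyz}.
  \]
  Every alternating trilinear form on $V$ can be written as
  $\det(u,-,-,-)$ for some $u\in V$. So we can choose a basis in which
  the components of $\rho$ vanish whenever an index equals~4. In a
  non-zero term of the sum, we would then have
  $x,a,b,c\in\{1,2,3\}$. But this forces $\Lambda^{xabc}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-negative}]
  Let $\dim V\leq4$ and $\omega=\omega^+=\omega^-$. Rotating the
  indices of $H$ by two places gives
  \[ \sem M-\sem N=H^{abcd}\Omega^+_{ac}\omega_{bd}
     =H^{abcd}\Omega^+_{ca}\omega_{db}
     =-H^{abcd}\Omega^+_{ca}\omega_{bd}.
  \]
  Hence $2(\sem M-\sem N)=H^{abcd}\omega_{ac}\omega_{bd}$. Rotating by
  one place shows that this number equals
  $H^{abcd}\omega_{db}\omega_{ac}$, which is its own negative. So
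  $M\equiv_4N$.

  Suppose that there is an isomorphism $M\to N$. In either diagram,
  deleting the $h$-boxes leaves the two components $\Omega^+$ and
  $\Omega^-$. Each has just one $g$-ring adjacent to $h$-boxes, and
  $g_1$ is the only box of this ring that is attached to an $f$-box. So
  the isomorphism matches up these rings, preserves their numbering,
  and restricts to isomorphisms of the attached copies of $v_\pm$. By
  Lemma~\ref{lem-three}, it sends $\Omega^+$ to $\Omega^+$ and
  $\Omega^-$ to $\Omega^-$, in each case preserving the order of the
  two inputs. The first input of $\Omega^+$ comes from $h_1$ in both
  diagrams, so $h_1$ is fixed, and therefore every $h_i$ is. But the
  first input of $\Omega^-$ comes from $h_2$ in $M$ and from $h_4$ in
  $N$, a contradiction.
\end{proof}

\subsection{Traces of words}

\begin{prop}\label{prop-words}
  Let $w,w'$ be non-empty words that have the same trace under every
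  substitution of complex $4\times4$-matrices for their letters. Then
  $w'$ is a cyclic shift of $w$.
\end{prop}

Substituting scalar matrices shows that each letter occurs equally
often in $w$ and $w'$. Let $\ell$ be their common length, and extend
both to $\ell$-periodic sequences indexed by $\Z$. Given a square matrix
$X_a$ for each letter $a$, put $X(i,j)=X_{w_i}X_{w_{i+1}}\cdots
X_{w_{j-1}}$ for $i\leq j$. If the matrices are invertible, put
$X(j,i)=X(i,j)^{-1}$. A prime always denotes the corresponding object
for $w'$.

The first lemma passes from short factors to long ones, in the spirit
of the theorem of Fine and Wilf \cite{FW65}. It uses the following
consequence of Amitsur's theorem that generic matrices generate a
division algebra (\cite{Ami55}; see \cite[\S3.2]{Row80}): {\em the value
of a non-commutative polynomial over $\C$ at matrices with independent
indeterminate entries is either zero or has non-zero determinant.}

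\begin{lem}\label{lem-long}
  For all $3\times3$-matrices $X_a$, all complex valued functions
  $\beta$ on the letters, and all $r\geq0$, the sum
  \[ S(r)=\sum_{i=0}^{\ell-1}X(i,i+r)\,\beta(w_{i+r}) \]
  is the same for $w$ and $w'$.
\end{lem}

\begin{proof}
  It suffices to treat matrices $X_a$ with independent indeterminate
  entries. Then $S(r)$ is defined for all $r\in\Z$. Let
  $E(r)=S(r)-S'(r)$.

  For a row vector $\xi$, a column vector $\eta$, and another function
  $\alpha$ on the letters, substitute for $a$ the $4\times4$-matrix
  \[ \begin{pmatrix}I&t\beta(a)\eta\\0&1\end{pmatrix}
     \begin{pmatrix}I&0\\\alpha(a)\xi&1\end{pmatrix}
     \begin{pmatrix}xX_a&0\\0&1\end{pmatrix}.
  \]
  Expand the trace of $w$ as a sum over closed walks on the two blocks.
  A term linear in $t$ enters the large block once and leaves it
  once. So for $1\leq r\leq\ell$, the coefficient of $tx^r$ is
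  \[ \sum_{i=0}^{\ell-1}\alpha(w_i)\,\xi X(i,i+r)\eta\,\beta(w_{i+r}). \]
  Taking $\alpha=1$ gives $E(r)=0$ for $1\leq r\leq\ell$. Replacing
  $(\alpha,\beta)$ by $(\beta,1)$ and each $X_a$ by its inverse
  transpose gives $E(-r)=0$ in the same range. Also $E(0)=0$, by the
  letter counts.

  Let $L$ be the invertible block matrix, indexed by $\Z/\ell$, with
  $X_{w_i}$ in position $(i,i+1)$ and zeros elsewhere. The block
  $(i,i+r)$ of $L^r$ is $X(i,i+r)$. Hence $E(r)=U(L\oplus L')^rW$ for
  matrices $U,W$ that do not depend on $r\in\Z$. Therefore every block
  matrix of the form $(E(i+j-\ell))_{0\leq i,j\leq m}$ has rank at most
  $6\ell$.

  Suppose that $r>\ell$ is minimal with $E(r)\neq0$. By Amitsur's
  theorem, $E(r)$ is invertible. For $m=\ell+r$, the block matrix has
  $E(r)$ along its antidiagonal and zeros above it. So its rank is
  $3(\ell+r+1)>6\ell$, a contradiction.
\end{proof}

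Given $2\times2$-matrices $T_a$, apply the lemma to
$X_a=\left(\begin{smallmatrix}xT_a&\eta\\0&1\end{smallmatrix}\right)$.
The upper right block of $X(i,i+s)$ is $\sum_{0\leq r<s}x^r\,
T(i,i+r)\eta$. Comparing coefficients of $x^r$, we get
\begin{equation}\label{eqn-corr}
  \sum_iT(i,i+r)\,\beta(w_{i+s})=\sum_iT'(i,i+r)\,\beta(w'_{i+s})
\end{equation}
for $0\leq r<s$. By periodicity, this holds for all $r\geq0$ and all
$s\in\Z$.

Assign distinct positive real numbers $q(a)$ to the letters, and write
$q_i=q(w_i)$. Taking $r=1$, $T_a=q(a)I$, and $\beta=q$ in
(\ref{eqn-corr}) shows that $\sum_i(q_{i+s}-q_i)^2$ is the same for both
words. So they have the same least period $p$, and (\ref{eqn-corr})
remains true with $i$ ranging over $\Z/p$. Let $\zeta=e^{2\pi
\sqrt{-1}/p}$, and write $\hat y(m)=\sum_{i=0}^{p-1}\zeta^{mi}y_i$ for
the Fourier transform of a $p$-periodic sequence $y$. From now on, let
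\[ T_a=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix}
   \begin{pmatrix}1&\eps q(a)\\\eps q(a)&1+\eps^2q(a)^2\end{pmatrix},
   \qquad\Delta=\tr T(0,p),
\]
where $z,\eps$ are indeterminates. Note that $\det T_a=1$. The next
lemma is modeled on Hochstadt's theorem that relates the closed spectral
gaps of Hill's equation to the period of its potential \cite{Hoc84}.

\begin{lem}\label{lem-irred}
  The polynomial $\Phi=\mu^{2p}-\Delta\mu^p+1$ in $\mu$ is irreducible
  over $\C(z,\eps)$.
\end{lem}

\begin{proof}
  By Gauss's lemma, it suffices to consider factorizations
  $\Phi=\Phi_1\Phi_2$ into monic polynomials over
  $\C[z^{\pm1},\eps]$. At $\eps=0$ we have $\Delta=z^p+z^{-p}$, so the
  $2p$ linear factors $\mu-\zeta^jz$ and $\mu-\zeta^jz^{-1}$ are
  distributed between $\Phi_1$ and $\Phi_2$. We claim that if $\hat
  q(l)\neq0$, then $\mu-\zeta^jz$ and $\mu-\zeta^{j+l}z^{-1}$ go to the
  same one.

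  Choose $z_0$ with $z_0^2=\zeta^l$, and put $\mu_0=\zeta^jz_0$ and
  $\sigma=z_0^p=\mu_0^p=\pm1$. Both linear factors vanish at
  $(z_0,\mu_0)$. Multiplying out gives
  \[ T(0,p)=\begin{pmatrix}
       z^p&\eps z^{2-p}\sum_iq_iz^{2i}\\
       \eps z^{p-2}\sum_iq_iz^{-2i}&z^{-p}
     \end{pmatrix}+O(\eps^2),
  \]
  with sums over $0\leq i<p$. Thus $\Delta=z^p+z^{-p}+O(\eps^2)$. A
  matrix $(m_{ij})$ of determinant~1 and trace $\Delta$ satisfies
  $\Delta^2-4=(m_{11}-m_{22})^2+4m_{12}m_{21}$. At $z=z_0$ this is
  $4|\hat q(l)|^2\eps^2+O(\eps^3)$, so the coefficient of $\eps^2$ in
  $\Delta$ at $z_0$ is $\sigma|\hat q(l)|^2$. In the local coordinates
  $z=z_0e^x$ and $\mu=\mu_0e^y$, we therefore have
  \[ \mu^{-p}\Phi=\sigma\bigl(p^2y^2-p^2x^2-|\hat q(l)|^2\eps^2\bigr)
     +\text{terms of order at least }3.
  \]
  A quadratic form of rank~3 is not a product of two linear forms. So
  $\Phi_1$ and $\Phi_2$ cannot both vanish at $x=y=\eps=0$, which proves
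  the claim.

  The support of $\hat q$ contains $0$ because $q$ is positive. It
  generates $\Z/p$ because $p$ is the least period. By the claim, all
  $2p$ linear factors go to the same $\Phi_i$, and the factorization is
  trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-words}]
  Taking traces in (\ref{eqn-corr}) with $r=p$ and $\beta=1$ gives
  $\Delta'=\Delta$. Adjoin a root $\mu$ of $\Phi$ to $\C(z,\eps)$, and
  let $\lambda=\mu^p$. Both $T(0,p)$ and $T'(0,p)$ have the distinct
  eigenvalues $\lambda^{\pm1}$. The field
  $\mathbb{K}=\C(z,\eps,\lambda)$ has degree at most~2 over
  $\C(z,\eps)$. By Lemma~\ref{lem-irred}, the elements
  $1,\mu,\ldots,\mu^{p-1}$ are therefore linearly independent over
  $\mathbb{K}$.

  The projection $(T(0,p)-\lambda^{-1}I)/(\lambda-\lambda^{-1})$ has
  rank one. Write it as a column $u_0$ times a row $v_0$, both over
  $\mathbb{K}$. Since these are eigenvectors for $\lambda$, the
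  sequences
  \[ u_i=\mu^i\,T(i,0)u_0,\qquad v_i=\mu^{-i}\,v_0T(0,i) \]
  are $p$-periodic. By the independence of the powers of $\mu$, {\em
  all the vectors $\hat u(m)$ and $\hat v(m)$ are non-zero}. Define
  $u',v'$ in the same way, with the same $\mu$. We have
  \[ u_iv_{i+r}=\mu^{-r}\,
     \frac{T(i,i+r+p)-\lambda^{-1}T(i,i+r)}{\lambda-\lambda^{-1}}.
  \]
  So by (\ref{eqn-corr}), $\sum_iu_iv_{i+r}\,\beta(w_{i+s})$ is the same
  for both words, for all $r,s\in\Z/p$. Take Fourier transforms in $r$
  and $s$. For $\beta=1$ and $\beta=q$, respectively, we get
  \begin{align*}
    \hat u(-m)\,\hat v(m)&=\hat u'(-m)\,\hat v'(m),\\
    \hat u(-m-l)\,\hat v(m)\,\hat q(l)
      &=\hat u'(-m-l)\,\hat v'(m)\,\hat q'(l).
  \end{align*}
  The first line equates two factorizations of a matrix of rank one. So
  there are non-zero scalars $c_m$ with $\hat v'(m)=c_m\hat v(m)$ and
  $\hat u'(-m)=c_m^{-1}\hat u(-m)$. The second line now becomes
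  \[ \hat q'(l)=\frac{c_{m+l}}{c_m}\,\hat q(l)
     \qquad\text{for all }m,l\in\Z/p.
  \]
  Those $l$ for which $c_{m+l}/c_m$ does not depend on $m$ form a
  subgroup of $\Z/p$, which contains the support of $\hat q$. On this
  subgroup the ratio is a character, so it equals $\zeta^{lt}$ for some
  integer $t$. Hence $\hat q'(l)=\zeta^{lt}\hat q(l)$ for all $l$. This
  means that $q'_i=q_{i-t}$, and thus $w'_i=w_{i-t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-positive}(a)]
  We may assume that $M$ and $N$ are simple and closed. By
  Lemma~\ref{lem-profile}, $N$ is also unary, so each diagram is a
  multiset of cyclic words. By the same lemma, the two products of
  traces are equal as polynomials in the entries of independent
  $4\times4$-matrices.

  The trace of a word of length $\ell$ is an irreducible polynomial.
  Indeed, it is homogeneous, and substituting $\diag(x_1,\ldots,x_4)$
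  for every letter turns it into the irreducible polynomial
  $x_1^\ell+\cdots+x_4^\ell$. Also, each trace has the value~4 at the
  identity matrices. By unique factorization, the cycles of $M$ and $N$
  can be paired off so that their traces are equal. Now apply
  Proposition~\ref{prop-words}.
\end{proof}

\subsection{Grounded diagrams}

\begin{proof}[Proof of Theorem~\ref{thm-positive}(b)]
  Make $M$ and $N$ simple, and close them with fresh boxes $s$ and $t$,
  omitting $t$ if the codomain is $I$. By Lemma~\ref{lem-profile}, $s$
  is the only box without inputs in either diagram. In $M$, walking
  backwards through first inputs always leads to $s$.

  The same holds in $N$. Otherwise, some such walk runs into a
  cycle. Color the wires of this cycle red and all others white. Then
  every box with a red output has a red first input. In a coloring of
  $M$ with the same profile, the backward walk from a red wire would
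  never reach $s$.

  Thus the wires of either diagram form an ordered forest: the roots are
  the outputs of $s$, and the children of the first input of a box are
  the outputs of that box. List the wires in depth-first order, parents
  before children. The {\em address} of a wire records the source label
  and output number of each wire on the path from its root down to it.
  Distinct wires have distinct addresses. Write $w^\circ$ for the first
  input of the box at which the wire $w$ ends.

  Given $w$, define a coloring $c_w$ as follows. The wire $w$ and its
  ancestors get color $P$, the other wires before $w$ get $L$, and the
  wires after $w$ get $R$. This coloring obeys three local rules:
  \begin{itemize}
  \item the outputs of $s$ read $L\cdots LPR\cdots R$;
  \item if the first input of a box is $P$, its outputs read $L\cdots
    LPR\cdots R$ or $R\cdots R$;
  \item if the first input is $L$ or $R$, all outputs have that color.
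  \end{itemize}
  Here any run of $L$'s or $R$'s may be empty. Conversely, every
  coloring that obeys the rules is $c_w$, where $w$ is the only $P$-wire
  without a $P$-child. The position of $w$ in the list is the number of
  wires not colored $R$.

  Fix a wire $w$ of $M$, and let $w'$ be the wire in the same position
  in $N$. Let $(x,x')$ be $(w,w')$ or $(w^\circ,w'^\circ)$. We claim
  that $x$ and $x'$ have the same address. Let $j\geq1$ be at most the
  length of the address of $x$. Refine $c_w$ by flagging the last $j$
  wires on the path from the root to $x$. This path does not contain
  both $L$ and $R$, so the refined coloring uses at most five colors. By
  Lemma~\ref{lem-profile}, $N$ has a coloring with the same profile.
  Without its flags, this coloring obeys the rules and has the same
  number of $R$-wires, so it is $c_{w'}$.

  Whether a wire is a $P$-wire without a $P$-child, or a flagged wire
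  without a flagged child, can be seen at the box where it ends. In $M$
  there is exactly one wire of each kind, namely $w$ and $x$, and they
  end at the same box. So the same is true in $N$, with the same box
  label and input numbers. Therefore the flagged wires of $N$ are the
  last $j$ wires on the path to $x'$. The source label and output number
  of the topmost flagged wire can also be read from the profile. Hence
  the addresses of $x$ and $x'$ agree in the $j$th entry from the
  end. Since the label $s$ occurs only in the first entry of an address,
  the claim follows.

  The bijection $w\mapsto w'$ thus preserves addresses, target labels,
  and input numbers, and it commutes with $w\mapsto w^\circ$. Identify
  each box other than $s$ with its first input. The source of $w$ is
  then its parent (or $s$), and its target is $w^\circ$. So the
  bijection is an isomorphism of diagrams.
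\end{proof}

\subsection{Diagrams of small diameter}

The halving step below is of the kind used to test sparse
non-commutative polynomials on small matrices \cite{AJMR17}.

\begin{proof}[Proof of Theorem~\ref{thm-positive}(c)]
  We may assume that $M$ and $N$ are simple. They have the same box
  labels, so we may also discard the boxes without ports. A {\em step}
  is an instruction to leave a box with a given label by a given port,
  and to arrive along that wire at a given port of a box with a given
  label. A sequence of steps can be followed from a box in at most one
  way. A {\em test} is a sequence of between $1$ and $2d+1$ steps. A box
  {\em passes} it if the steps can be followed from that box and lead
  back to it. The {\em type} of a box is the set of tests that it
  passes.

  If boxes $x,y$ have the same type, then some isomorphism of their
  components sends $x$ to $y$. To see this, choose for each box $b$ in
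  the component of $x$ a shortest sequence $\pi_b$ of steps from $x$ to
  $b$. For each step $e$ from $b$ to $b'$, the box $x$ passes the test
  $\pi_b\,e\,\pi_{b'}^{-1}$, and hence so does $y$. Following $\pi_b$
  from $y$ therefore defines a map that preserves labels and wiring and
  sends $x$ to $y$. There is such a map in the other direction too. Both
  composites fix a box, so they are identities by connectedness.

  Suppose that $M$ and $N$ are not isomorphic. Then some type occurs a
  different number of times in $M$ and in $N$. There are at most $2k$
  such types. While more than one remains, choose a test on which the
  remaining ones disagree, and keep the smaller side. After at most
  $\lfloor\log_22k\rfloor$ tests, just one is left. So some pattern of
  outcomes of these tests is shown by different numbers of boxes in $M$
  and in $N$. By inclusion and exclusion, there is a subset $\mathcal T$
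  of the chosen tests such that the numbers of boxes passing all of
  $\mathcal T$ differ. It is non-empty, as $M$ and $N$ have equally many
  boxes.

  For a box $x$ that passes all of $\mathcal T$, run these tests in a
  fixed order. Color the wires $1,2,\ldots$ as they are first traversed,
  and color all other wires~$0$. This uses at most $n$ colors. The
  coloring determines $x$, as the end of wire~1 named by the first
  step. Moreover, whether a coloring arises in this way depends only on
  its profile. Indeed, the profile shows whether each non-zero color is
  used on at most one wire, and if so, how these wires join the boxes.
  By Lemma~\ref{lem-profile}, equally many boxes of $M$ and of $N$ pass
  all of $\mathcal T$, a contradiction.
\end{proof}

\section{Generalizations}\label{sec-general}

\paragraph{Other rings and signatures}

The proof of Theorem~\ref{thm-negative} uses neither the dagger nor any
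bound on $\dim\sem B$, and it also works with $B=A$. In fixed
dimensions, the equation is a polynomial identity with integer
coefficients. It therefore holds for free modules of rank at most~4 over
every commutative ring. In particular, the completeness theorem of
\cite{HHP08} for traced symmetric monoidal categories also fails in
dimension~4.

\paragraph{Inverses}

Proposition~\ref{prop-words} extends to words with inverses, at the cost
of doubling the dimension.

\begin{cor}
  Two elements of a finitely generated free group that have the same
  trace in every representation into $\mathrm{SL}_8(\C)$ are
  conjugate. Moreover, the trace of a single such representation
  separates all conjugacy classes.
\end{cor}

\begin{proof}
  Let $w,w'$ be cyclically reduced words for the two conjugacy classes,
  of lengths $\ell\geq\ell'$, where we may assume $\ell\geq1$. Sending
  one generator to $\diag(t,t,t^{-2},1,\ldots,1)$ and the others to $I$
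  shows that $w$ and $w'$ have the same exponent sums. By scaling, their
  traces then agree in all representations into $\mathrm{GL}_8(\C)$.

  Regard the generators and their inverses as separate letters. Choose
  distinct lines $L_a\subset\C^2$, one for each letter, and let $P_a$ be
  the projection onto $L_a$ along $L_{a^{-1}}$. For arbitrary invertible
  $4\times4$-matrices $X_a$, one for each letter, and $t\neq0$, put
  \[ \rho(a)=t\,P_a\otimes X_a+t^{-1}P_{a^{-1}}\otimes(X_{a^{-1}})^{-1}. \]
  Then $\rho(a)\rho(a^{-1})=I$, so $\rho$ is a representation. The
  coefficient of $t^\ell$ in $\tr\rho(w)$ is $\tr w(P)\cdot\tr w(X)$,
  where $w(P)$ and $w(X)$ are obtained by substituting letter by letter.
  The $P_a$ have rank one, and $P_aP_b=0$ only for $b=a^{-1}$. As $w$ is
  cyclically reduced, $\tr w(P)\neq0$. Taking all $X_a=I$ shows that
  $\ell'=\ell$ and $\tr w(P)=\tr w'(P)$. Hence $\tr w(X)=\tr w'(X)$ for
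  all invertible $X_a$, and by continuity for all $X_a$. By
  Proposition~\ref{prop-words}, $w'$ is a cyclic shift of $w$.

  The last assertion holds because the irreducible variety
  $\mathrm{SL}_8(\C)^r$ is not a countable union of proper
  subvarieties.
\end{proof}

Thus finitely generated free groups have property (A) of \cite{LLM17},
contrary to Conjecture~1 of that paper.

\paragraph{Open problems}

For unary diagrams, the least complete dimension is 3 or 4, by Par\'e's
identity and Theorem~\ref{thm-positive}(a). We do not know which. For
arbitrary diagrams, a complete dimension must be at least~5, and we do
not know whether one exists. By Theorem~\ref{thm-positive}, neither side
of a counterexample in dimension~5 can be unary or grounded.

\begin{thebibliography}{99}

\bibitem{Ami55} S.~A. Amitsur. The $T$-ideals of the free ring.
  {\em J. London Math. Soc.}, 30:470--475, 1955.

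\bibitem{AJMR17} V.~Arvind, P.~S. Joglekar, P.~Mukhopadhyay, and
  S.~Raja. Randomized polynomial time identity testing for
  noncommutative circuits. In {\em Proceedings of STOC}, 2017.

\bibitem{DK26} D.~Das and A.~Kabiraj. Non-injectivity of the trace map
  for character varieties. arXiv:2605.18649, 2026.

\bibitem{FW65} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for
  periodic functions. {\em Proc. Amer. Math. Soc.}, 16:109--114, 1965.

\bibitem{GM95} F.~A. Gr\"unbaum and C.~C. Moore. The use of higher-order
  invariants in the determination of generalized Patterson cyclotomic
  sets. {\em Acta Cryst. A}, 51:310--323, 1995.

\bibitem{HHP08} M.~Hasegawa, M.~Hofmann, and G.~Plotkin. Finite
  dimensional vector spaces are complete for traced symmetric monoidal
  categories. In {\em Pillars of Computer Science}, LNCS 4800,
  pages 367--385. Springer, 2008.

\bibitem{Hoc84} H.~Hochstadt. A generalization of Borg's inverse theorem
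  for Hill's equations. {\em J. Math. Anal. Appl.}, 102:599--605, 1984.

\bibitem{Kap26} I.~Kapovich. On quantitative aspects of trace
  polynomials. arXiv:2605.25265, 2026.

\bibitem{Kis14} A.~Kissinger. Finite matrices are complete for
  (dagger-)hypergraph categories. arXiv:1406.5942, 2014.

\bibitem{LLM17} S.~Lawton, L.~Louder, and D.~B. McReynolds. Decision
  problems, complexity, traces, and representations.
  {\em Groups Geom. Dyn.}, 11:165--188, 2017.

\bibitem{Peb04} L.~Pebody. The reconstructibility of finite abelian
  groups. {\em Combin. Probab. Comput.}, 13:867--892, 2004.

\bibitem{Row80} L.~H. Rowen. {\em Polynomial Identities in Ring
  Theory}. Academic Press, 1980.

\bibitem{Sel07} P.~Selinger. Dagger compact closed categories and
  completely positive maps. {\em Electron. Notes Theor. Comput. Sci.},
  170:139--163, 2007.

\bibitem{Sel12} P.~Selinger. Finite dimensional Hilbert spaces are
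  complete for dagger compact closed categories.
  {\em Log. Methods Comput. Sci.}, 8(3:06):1--12, 2012.

\end{thebibliography}

\end{document}
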